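\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsmath}
\newcommand{\prob}{{\mathbb P}}
\newcommand{\expn}{{\mathbb E}}
\newcommand{\tp}{^{\rm T}}
\newcommand{\done}{\hfill\rule{0.5ex}{2ex}\medskip}
\newtheorem{thm}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}

\begin{document}
\title{Coverage Accuracy of Every Order for General Estimators and under Long-Range Dependence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}\bf ABSTRACT\end{center}
Resampling methods that apply to general estimators have low accuracy, while highly accurate methods rely on smoothness, a normal limit and short-range dependence. We give a block calibration that is both general and accurate. Suppose that the distribution of an estimator has an asymptotic expansion in powers of $n$ with remainder $O(n^{-r})$, and that the mixing coefficients decay at the same rate. Then the calibrated confidence bound has coverage error $O(n^{-r+\delta})$, with $\delta>0$ as small as desired. The procedure is not told the limit law, the coefficients, the exponents or $r$, and the exponent $r$ cannot be improved. For the mean of a long-memory linear process with unknown memory parameter, short-run dynamics and innovation law, the same calibration gives coverage error of any prescribed polynomial order. The bounds are not randomized, and they agree to first order with those based on the true quantile.

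\section{Introduction}
Resampling theory offers a choice between generality and accuracy. Subsampling is valid for almost any estimator with a limit law, but its coverage error decays slowly. The bootstrap and its iterates are much more accurate, but mainly for smooth, asymptotically normal estimators, and they lose accuracy when the data are dependent. Lee and Lai (2008) showed that a double block bootstrap has coverage error $O(n^{-2/3})$ for smooth functions of means of a weakly dependent series, with no analytic work by the user. They left open the treatment of von Mises functionals, estimating functions and long-range dependence. Behind these problems lies one question. What makes high coverage accuracy possible, and can a single automatic procedure deliver it wherever it is possible?

We show that, for mixing data, it is enough that the distribution of the estimator has an asymptotic expansion. The limit need not be normal, the estimator need not be smooth, and the bootstrap need not be consistent. The exponents in the expansion may be unknown real numbers, and logarithms may occur. One procedure attains the order of the remainder, up to an arbitrarily small power of $n$. If expansions of all orders exist and mixing is fast, its coverage error is smaller than every power of $n$. We then apply the procedure to filtered data and obtain bounds of any prescribed order for the mean of a long-memory linear process, with no mixing assumption.

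For independent data and smooth estimators, bootstrap iteration gives arbitrarily high order (Hall and Martin, 1988); He, Lam and Yan (2026) reduce the cost of second-order accuracy. For weakly dependent data, G\"otze and K\"unsch (1996) obtain error $O_p(n^{-3/4+\delta})$ with a suitably Studentized block bootstrap. Subsampling is due to Politis and Romano (1994). The work closest to ours improves it by Richardson extrapolation over block lengths: see Bickel and Yahav (1988), Bertail (1997), Bickel, G\"otze and van Zwet (1997) and Bertail and Politis (2001). These authors cancel leading terms of known order, and their accuracy is limited by the sampling noise of the estimated distribution. We learn the orders from the data, and we prevent the noise from affecting coverage.

Under long-range dependence the block bootstrap can fail (Lahiri, 1993). Subsampling remains valid to first order (Hall, Jing and Lahiri, 1998; Nordman and Lahiri, 2005; Bai and Taqqu, 2017). Andrews, Lieberman and Marmer (2006) obtain refinements in parametric Gaussian models. Poskitt, Grose and Martin (2015) give the rate $O_p(n^{-1+\delta})$ for a prefiltered sieve bootstrap estimate of the law of a standardized statistic, under assumptions on its characteristic function. We know of no earlier confidence bound for the mean of such a process, with unspecified dynamics, whose coverage error is $o(n^{-1})$.

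Several of our tools are borrowed. Exponents are found by a version of Prony's method. Critical values are found by the recursion of Robbins and Monro (1951) with a constant step. In online conformal prediction this recursion is known to control coverage averaged over time (Gibbs and Cand\`es, 2021; Angelopoulos, Cand\`es and Tibshirani, 2023), and its stationary law is studied in optimization by Dieuleveut, Durmus and Bach (2020). We also use flat-top kernels (Politis and Romano, 1999), and the fact that filters with vanishing moments decorrelate long-memory series (Flandrin, 1992).

Section~2 describes the procedure. Section~3 states the upper bounds and a matching lower bound. Section~4 gives examples and Section~5 concludes. Proofs are in the Appendix.

\section{Extrapolation and coverage calibration}
\subsection{Subsampling confidence bound}
Let $X_1,\ldots,X_n$ be observations from a strictly stationary sequence, and fix $\alpha\in(0,1)$. Let $\hat\theta_b$ be an estimator of a real parameter $\theta$, computed from $b$ consecutive observations, with known rate $b^{-\tau}$, $\tau>0$. Write $G_b$ for the distribution function of the root
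\[T_b=b^\tau(\theta-\hat\theta_b).\]
The upper bound $\hat\theta_N+N^{-\tau}\hat q$ covers $\theta$ exactly when $T_N\le\hat q$. If $\hat q$ is independent of $T_N$, its coverage probability is $\expn\,G_N(\hat q)$.

Subsampling takes $\hat q$ to be an empirical quantile of roots from blocks of length $\ell\ll N$. This causes two errors. First, $G_\ell$ differs from $G_N$. Second, the noise in $\hat q$ passes through the nonlinear function $G_N$. Steps 2 and 3 below remove the first error, and Step 4 removes the second.

\subsection{The calibration}
Put
\[m=\lceil\log\log n\rceil,\quad M=m^3,\quad L=\lceil(\log n)^2\rceil,\quad \ell_0=2^{\lceil m^{-1}\log_2n\rceil}.\]
The inputs are a target length $N$, a block length $\ell$ which is a power of two, a batch size $K$, and a rule for computing a statistic $C_b$ from a stretch of data. A {\em batch at length $b$} consists of $K$ values of $C_b$, each computed from its own stretch. No stretch is used twice. Fix a real Schwartz function $\psi$ whose Fourier transform equals one near the origin, and put $h=K^{-1/4}$ and $\psi_h=h^{-1}\psi(\cdot/h)$. We always take $n$ large enough for the definitions to make sense.

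\medskip\noindent
1. {\em Pilot} --- Take a batch at length $\ell$. Let $q_-,q_0,q_+$ be its empirical quantiles at levels $\alpha-1/m$, $\alpha$ and $\alpha+1/m$.

\medskip\noindent
2. {\em Exponents} --- For $i=0,\ldots,2m$, take a batch at length $2^i\ell_0$, with empirical distribution function $\hat G_i$. Among monic polynomials $Q(z)=\sum_{i=0}^mQ_iz^i$ with all zeros in $[0,1]$, let $\hat Q$ be a measurably chosen minimizer of
\[\Delta(Q)=\max_{0\le j\le m}\sup_x\Big|\sum_{i=0}^mQ_i\hat G_{i+j}(x)\Big|.\]

\noindent
3. {\em Extrapolation} --- Put $\xi=\log_2(N/\ell)$. Let $w(z)=\sum_{i=0}^{M-1}w_iz^i$ be the Hermite interpolant of $z^\xi$ at the $M$ zeros of $\hat Q^{m^2}$, counted with multiplicity.

\medskip\noindent
4. {\em Tracking} --- For $l=1,\ldots,L$ and $0\le i<M$, take a batch at length $2^i\ell$, with empirical distribution function $\hat G_{l,i}$. Put
\begin{equation}\label{eq:rm}
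\hat F_l=\sum_{i=0}^{M-1}w_i\,\hat G_{l,i}*\psi_h,\qquad q_l=q_{l-1}-m^{-1}\{\hat F_l(q_{l-1})-\alpha\}.
\end{equation}
The critical value $\hat q$ is the point of $[q_-,q_+]$ nearest to $q_L$.

\medskip
The procedure uses $J=K(2m+2+LM)=Kn^{o(1)}$ statistics, at lengths no greater than $2^M\ell=\ell n^{o(1)}$.

\subsection{Confidence bounds}
{\em General estimators.} Fix $\epsilon\in(0,1)$, and take $\ell=2^{\lfloor(1-\epsilon)\log_2n\rfloor}$ and $K=\lceil n^{\epsilon/2}\rceil$. Place the $J$ blocks at the end of the series, each preceded by a gap of $\ell$ observations. They occupy $n^{1-\epsilon/2+o(1)}$ positions. The first $N$ observations remain, with $N/n\to1$, and these give $\hat\theta_N$.

For a trial value $\vartheta$, use $C_b=b^\tau(\vartheta-\hat\theta_b)$ in Steps 1 and 4. In Step 2 use $C_b=b^\tau(\tilde\theta-\hat\theta_b)$, where $\tilde\theta$ is the median of the estimates from the pilot blocks. The output $\hat q(\vartheta)$ is continuous in $\vartheta$. The upper confidence bound is
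\[{\cal I}(\alpha)=\sup\{\vartheta:N^\tau(\vartheta-\hat\theta_N)\le\hat q(\vartheta)\}.\]
More generally, let $T_b(\vartheta)$ be any real root, such as a self-normalized or likelihood ratio statistic. The parameter may then be a vector and no rate need be known. Using $C_b=T_b(\vartheta)$ in all steps gives the confidence set
\[{\cal S}(\alpha)=\{\vartheta:T_N(\vartheta)\le\hat q(\vartheta)\}.\]

\medskip\noindent
{\em The mean under long memory.} Let $\theta=\expn X_1$. Fix an integer $k\ge2$ and a nonnegative $C^\infty$ function $\varphi$ with compact support in $(0,1)$ and integral one. From $kb$ consecutive observations form the tapered batch means and their self-normalized root:
\[Y_i=\frac{\sum_t\varphi(t/b-i+1)X_t}{\sum_t\varphi(t/b)},\qquad T_b=\frac{\theta-\bar Y}{S},\]
where $\bar Y=k^{-1}\sum_{i=1}^kY_i$ and $S^2=\sum_{i=1}^k(Y_i-\bar Y)^2$.

Fix integers $\kappa\ge2$ and $\nu\ge1$, put $B=b^\kappa$, and define a moving average and a filtered series by
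\[{\cal M}X_t=\frac{\sum_u\varphi(u/B)X_{t-u}}{\sum_u\varphi(u/B)},\qquad\tilde X=(1-{\cal M})^\nu X.\]
Let $\tilde Y_1,\ldots,\tilde Y_k$ be the batch means of $\tilde X$, and let $C_b$ be their root with $0$ in place of $\theta$. Thus $C_b$ uses at most $kb+\nu B$ consecutive observations and involves no unknown quantity.

Take $\ell=2^{\lfloor(4\kappa)^{-1}\log_2n\rfloor}$ and $K=\lceil n^{1/4}\rceil$. Place the $J$ stretches at the end of the series, each preceded by a gap of $\lceil n^{1/2}\rceil$ observations. They occupy $n^{3/4+o(1)}$ positions. Compute $\bar Y$ and $S$ from the first $kN$ observations, with $b=N$ as large as the remaining data allow. The bound is
\[{\cal J}(\alpha)=\bar Y+S\hat q.\]

\section{Theory}
Let $\beta(g)$ be the coefficient of absolute regularity between $\{X_t:t\le0\}$ and $\{X_t:t>g\}$. For $r>0$ we use the following conditions.
\begin{itemize}
\item[(A1)] There are a distribution function $G$, a finite and possibly empty set $\Lambda\subset(0,r)\times\{0,1,2,\ldots\}$, and functions $c_{\rho,a}$ such that, for $b\ge b_0$,
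\[\sup_x\Big|G_b(x)-G(x)-\sum_{(\rho,a)\in\Lambda}b^{-\rho}(\log b)^ac_{\rho,a}(x)\Big|\le C_0b^{-r}.\]
The functions $G$ and $c_{\rho,a}$ are bounded and H\"older continuous on ${\mathbb R}$. They are infinitely differentiable near a point $x_\alpha$ at which $G(x_\alpha)=\alpha$ and $G'(x_\alpha)>0$.
\item[(A2)] $\beta(g)\le C_0g^{-r}$ for all $g\ge1$.
\end{itemize}
None of the quantities in these conditions enters the procedure.

\begin{thm}\label{thm:gen}
Fix $\epsilon\in(0,1)$.
\begin{itemize}
\item[(i)] Suppose only that $\beta(g)\to0$ and that $T_b$ has a limit law $G$ which is continuous and strictly increasing at a point $x_\alpha$ with $G(x_\alpha)=\alpha$. Then ${\cal I}(\alpha)=\hat\theta_N+N^{-\tau}\{x_\alpha+o_p(1)\}$, and its coverage probability tends to $\alpha$.
\item[(ii)] Under (A1) and (A2),
\begin{equation}\label{eq:main}
\prob\{\theta\le{\cal I}(\alpha)\}=\alpha+O\big(n^{-r+(1+r)\epsilon}\big).
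\end{equation}
This holds uniformly over processes and estimators that satisfy (A1) and (A2) with the same constants and functions.
\item[(iii)] If the law of a general root $T_b(\theta)$ satisfies (A1), and (A2) holds, then $\prob\{\theta\in{\cal S}(\alpha)\}$ also satisfies (\ref{eq:main}).
\end{itemize}
\end{thm}

The reason for (\ref{eq:main}) can be seen in (\ref{eq:rm}). If the sequence $q_l$ were stationary, taking expectations would give $\expn\hat F_l(q_{l-1})=\alpha$ exactly, however noisy $\hat F_l$ is. The recursion forgets its starting point geometrically fast, so this identity holds up to a negligible error. Coverage therefore depends on the bias of $\hat F_l$ and not on its variance. Bias is linear in the block distributions and can be removed by extrapolation. The choice $2k=\ell$ of Lee and Lai (2008) cancels one term of an expansion in the block length. Steps 2 and 3 cancel every term, without knowing what the terms are.

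Since the procedure does not depend on $r$, Theorem~\ref{thm:gen} has the following consequence.

\begin{coro}
If (A1) and (A2) hold for arbitrarily large $r$, then for any fixed $\epsilon$ the coverage error of ${\cal I}(\alpha)$ is $O(n^{-A})$ for every $A>0$.
\end{coro}

For long memory we assume the following.
\begin{itemize}
\item[(B1)] $X_t=\theta+\sum_{j\ge0}a_je_{t-j}$, where $\sum_ja_jz^j=(1-z)^{-d}\eta(z)$ and $|d|<1/2$. The coefficients of the power series $\eta$ are real and decay faster than every power, and $\eta(1)\ne0$.
\item[(B2)] The $e_t$ are independent and identically distributed, with mean zero, finite moments of all orders, and a density of bounded variation.
\end{itemize}
These conditions cover long memory, short memory and antipersistence, and include fractional ARIMA processes of unknown orders. No expansion is assumed here; we prove the one that is needed.

\begin{thm}\label{thm:lrd}
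Let $r>0$ and $d_0<1/2$. Choose $\kappa\ge1+4r/(1-2d_0)$ and $\nu\ge10(r+1)$. For every process satisfying (B1) and (B2) with $d\le d_0$,
\[\prob\{\theta\le{\cal J}(\alpha)\}=\alpha+O(n^{-r}).\]
Moreover $\hat q=x_\alpha+O_p(n^{-c})$ for some $c>0$, where $x_\alpha$ is the $\alpha$th quantile of the limit law of $T_b$.
\end{thm}

Thus ${\cal J}(\alpha)$ agrees to first order with the self-normalized bound that one would use if $d$ were known.

The exponent $r$ in Theorem~\ref{thm:gen} cannot be improved by any method that has the same first-order endpoint. Consider independent observations with upper endpoint $\theta$, and take $\hat\theta_b=\max(X_1,\ldots,X_b)$ and $\tau=1$. Let $P_0$ be the uniform law on $[\theta-1,\theta]$, for which $x_\alpha=-\log(1-\alpha)$. Let ${\cal P}_r$ consist of the laws with endpoint $\theta$ for which $G_b$ differs from its version under $P_0$ by at most $b^{-r}$, for every $b$. By Section~4, (A1) holds on ${\cal P}_r$ with common constants and functions. Hence (\ref{eq:main}) holds uniformly on ${\cal P}_r$.

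\begin{thm}\label{thm:low}
Let $U_n$ be any sequence of upper bounds such that $n(U_n-\hat\theta_n)\to x_\alpha$ in probability under $P_0$. Then
\[\liminf_{n\to\infty}\;n^r\sup_{P\in{\cal P}_r}|P(\theta\le U_n)-\alpha|>0.\]
\end{thm}
The bound ${\cal I}(\alpha)$ satisfies this hypothesis, since $\hat\theta_N=\hat\theta_n$ with probability $N/n$.

\section{Examples}
{\em Functionals and estimating equations.} An Edgeworth series, consisting of a normal distribution function and terms $b^{-j/2}$ times a polynomial times the normal density, has the form (A1). So Theorem~\ref{thm:gen} turns any theorem that supplies such a series into a confidence bound of the same order. Such theorems include those of Bhattacharya and Ghosh (1978) for minimum contrast estimators, Bickel, G\"otze and van Zwet (1986) for $U$-statistics, and G\"otze and Hipp (1983) for dependent sums. For von Mises functionals and estimating functions, only the expansion of the un-Studentized estimator is required. No expansion of a Studentized statistic or of a bootstrap distribution is needed.

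\medskip\noindent
{\em A nonnormal limit with unknown exponents.} The bootstrap is inconsistent for the sample maximum (Bickel and Freedman, 1981). Suppose that the data are independent and that, as $u\downarrow0$,
\[H(u):=\prob(\theta-X_1\le u)=\lambda u+\sum_{j=1}^p\lambda_ju^{1+\gamma_j}+O(u^{1+r}),\]
with $\lambda>0$ and $0<\gamma_j<r$, all unknown. Then $1-G_b(x)=\{1-H(x/b)\}^b$ for $x\ge0$.

Take a large constant $C$. For $0\le x\le C\log b$, expand $b\log\{1-H(x/b)\}$ and then the exponential. This gives $e^{-\lambda x}$ plus finitely many multiples of $b^{-\rho}x^se^{-\lambda x}$, with uniform remainder $O(b^{-r})$. Here $s\ge1$, and $\rho<r$ lies in the additive semigroup generated by $1$ and the $\gamma_j$. For $x>C\log b$, these terms are $O(b^{-r})$, and so is $1-G_b(x)$ by monotonicity. Hence (A1) and (\ref{eq:main}) hold. If $H$ is infinitely differentiable at $0$, the coverage error is smaller than every power of $n$.

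\medskip\noindent
{\em Only a rate of convergence.} With $\Lambda$ empty, (A1) is a Berry--Esseen bound towards a smooth limit. Theorem~\ref{thm:gen} then gives essentially the accuracy available to someone who knows that limit, including all its nuisance parameters. For isotonic regression, Han and Kato (2022) give bounds of this kind with any $r<1/3$.

\section{Conclusion}
For mixing data, the existence of an asymptotic expansion is enough for an automatic procedure to attain its order of accuracy. For the mean of a long-memory linear process, every order is attainable without estimating the memory parameter or fitting a model. The only computation on the data is to evaluate a statistic on blocks, once per block.

The results have limits. They concern coverage. A vanishing fraction of the data is set aside, and the endpoints are shown to match the ideal ones only to first order. The tuning constants were chosen to simplify the proofs, the factors $n^{o(1)}$ are large, and we make no claim about moderate samples. Theorem~\ref{thm:lrd} uses linearity. It does not cover nonlinear transforms of long-memory Gaussian series, for which accuracy of every order remains open.

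\section{Appendix}
A quantity is {\em negligible} if it is $O(n^{-A})$ for every $A$. The letters $C,c,c',c_1,c_2$ denote positive constants not depending on $n$, and $n$ is large.

\subsection{Proof of Theorem~\ref{thm:gen}}
In Lemmas~\ref{lem:prony}--\ref{lem:core} we assume (A1) for the laws $G_b$ of the statistics $C_b$, and that
\begin{equation}\label{eq:sizes}
n^c\le\ell\le Nn^{-c},\qquad N\le n,\qquad n^c\le K\le\min(n,\ell^r).
\end{equation}
Put $c_{0,0}=G$. Let ${\cal R}$ be the set of exponents $\rho$, including $0$, for which some $c_{\rho,a}$ is not identically zero, and let $a_\rho$ be the largest such $a$. Put $z_\rho=2^{-\rho}$ and
\[G_b^\circ=\sum_{\rho\in{\cal R}}\sum_{a\le a_\rho}b^{-\rho}(\log b)^ac_{\rho,a},\]
so that $\sup|G_b-G_b^\circ|\le C_0b^{-r}$. Note that $n^{1/m}\le\ell_0=n^{o(1)}$ and $2^m=\ell_0^{o(1)}$.

\begin{lem}\label{lem:prony}
If $\sup|\hat G_i-G^\circ_{2^i\ell_0}|\le C\ell_0^{-r}$ for $0\le i\le2m$, then $|\hat Q(z_\rho)|\le n^{-c_1/m}$ for all $\rho\in{\cal R}$.
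\end{lem}
{\em Proof.} For fixed $x$, the sequence $j\mapsto G^\circ_{2^j\ell_0}(x)$ is a linear combination of the $p=\sum_\rho(a_\rho+1)$ sequences $j^az_\rho^j$, $a\le a_\rho$. For large $n$ we have $p\le m$. The polynomial
\[Q^\circ(z)=z^{m-p}\prod_{\rho\in{\cal R}}(z-z_\rho)^{a_\rho+1}\]
is then allowed in Step 2, and as a filter it annihilates these sequences. Every allowed polynomial has $\sum_i|Q_i|\le2^m$. Hence $\Delta(\hat Q)\le\Delta(Q^\circ)\le C2^m\ell_0^{-r}$, and so
\[\Big|\sum_i\hat Q_iG^\circ_{2^{i+j}\ell_0}(x)\Big|\le2C2^m\ell_0^{-r}\qquad(0\le j<p,\ x\in{\mathbb R}).\]
As a function of $j$, this sum is again a combination of the $p$ sequences. The coefficient of $j^{a_\rho}z_\rho^j$ is
\[\ell_0^{-\rho}(\log2)^{a_\rho}c_{\rho,a_\rho}(x)\hat Q(z_\rho).\]
The restrictions of the $p$ sequences to $0\le j<p$ are linearly independent and do not depend on $n$. So every coefficient is $O(2^m\ell_0^{-r})$. Choosing $x$ with $c_{\rho,a_\rho}(x)\ne0$ gives $|\hat Q(z_\rho)|=O(2^m\ell_0^{\rho-r})$. Since $\rho<r$, the lemma follows.\done

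\begin{lem}\label{lem:weights}
We always have $\sum_i|w_i|\le W:=(2\log_2n)^M=n^{o(1)}$. If the conclusion of Lemma~\ref{lem:prony} holds, then $\sum_iw_i-1$ and $\sup|\sum_iw_iG^\circ_{2^i\ell}-G_N^\circ|$ are negligible.
\end{lem}
{\em Proof.} By (\ref{eq:sizes}), $c\log_2n\le\xi\le\log_2n$. For $j\le\xi$, a divided difference of order $j$ of $z^\xi$ at points of $[0,1]$ is at most $\xi^j/j!$ in absolute value. Newton's formula therefore gives $\sum_i|w_i|\le\sum_{j<M}(2\xi)^j\le W$.

The interpolation error is
\[z^\xi-w(z)=\hat Q(z)^{m^2}R(z),\]
where $R(z)$ is the divided difference of order $M$ at the nodes and $z$. Fix $a$. On $[0,1]$, the derivatives of $R$ of order at most $a$ are bounded by $\xi^{M+a}=n^{o(1)}$. The polynomial $\hat Q^{m^2}$ is a product of $M$ linear factors, each bounded by one on $[0,1]$. So its derivatives of order at most $a$ are bounded by $M^a|\hat Q|^{m^2-a}$. By Leibniz's rule, the derivatives of $z^\xi-w(z)$ at $z_\rho$, of orders $0,\ldots,a$, are at most $n^{o(1)-c_1m/2}$, which is negligible. Finally,
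\[\sum_iw_i(2^i\ell)^{-\rho}\{\log(2^i\ell)\}^a=\ell^{-\rho}\Big\{\log\ell+(\log2)\,z\frac{d}{dz}\Big\}^aw(z)\Big|_{z=z_\rho},\]
and the same operator applied to $z^\xi$ gives $N^{-\rho}(\log N)^a$.\done

\begin{lem}\label{lem:core}
Suppose that the $J$ statistics are independent. Then $|\hat q-x_\alpha|\le n^{-c'}$ outside an event of negligible probability, and
\[\expn\,G_N(\hat q)=\alpha+O(W\ell^{-r}).\]
This remains true if each batch in Step 2 is translated by a function of the pilot batch which is at most $n^{-c}$ in absolute value outside an event of negligible probability.
\end{lem}
{\em Proof.} Add an independent set of batches with index $l=L+1$. Let ${\cal G}$ be the event that the translations are at most $n^{-c}$ and that, before translation, every batch has an empirical distribution function within $K^{-1/2}\log n$ of its $G_b$. For one batch the latter fails with probability at most $2e^{-2(\log n)^2}$ (Massart, 1990). So ${\cal G}^c$ has negligible probability.

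Let ${\cal G}_0$ be the part of these requirements that concerns Steps 1 and 2. We condition on the data of those steps and assume ${\cal G}_0$. The conditional probability of ${\cal G}^c$ is still negligible. The $G_b^\circ$ are uniformly H\"older continuous and $\ell_0=n^{o(1)}$, so the hypothesis of Lemma~\ref{lem:prony} holds. Thus Lemma~\ref{lem:weights} applies.

Choose a compact interval $I$, centred at $x_\alpha$ and inside the region of smoothness in (A1), on which $G'\ge2f>0$. The moments of $\psi$ of positive order vanish, its tails decay rapidly, and $h\le n^{-c/4}$. Consequently, for $j=0,1$,
\begin{equation}\label{eq:smooth}
\sup_I|(G_b^\circ*\psi_h)^{(j)}-(G_b^\circ)^{(j)}|\ \mbox{ is negligible, uniformly in } b.
\end{equation}
Let $\bar F=\sum_iw_iG_{2^i\ell}*\psi_h$ be the conditional mean of $\hat F_l$. By (A1), Lemma~\ref{lem:weights} and (\ref{eq:smooth}),
\begin{equation}\label{eq:bias}
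\sup_I|\bar F-G_N|=O(W\ell^{-r}).
\end{equation}

On ${\cal G}$ we have $\sup|\hat G_{l,i}-G^\circ_{2^i\ell}|=O(K^{-1/2}\log n)$, because $\ell^{-r}\le K^{-1}$. Differentiating a convolution with $\psi_h$ costs a factor $h^{-1}=K^{1/4}$. Hence, by (\ref{eq:smooth}),
\begin{equation}\label{eq:c1}
\sup_I|(\hat G_{l,i}*\psi_h)^{(j)}-G^{(j)}|\le n^{-c_2}\qquad(j=0,1).
\end{equation}
By Lemma~\ref{lem:weights}, it follows that $f\le\hat F_l'\le C$ on $I$ and $|\hat F_l(x_\alpha)-\alpha|\le n^{-c_2/2}$. So the map
\[\Gamma_l(x)=x-m^{-1}\{\hat F_l(x)-\alpha\}\]
has derivative in $[0,1-f/m]$ on $I$. For small $c'>0$ it maps $I_n=[x_\alpha-n^{-c'},x_\alpha+n^{-c'}]$ into itself. On ${\cal G}_0$, for small $c'$, we also have $q_0\in I_n\subset[q_-,q_+]$ and $q_+-q_-=O(1/m)$. Thus $\hat q=q_L\in I_n$ on ${\cal G}$.

Conditionally, $\Gamma_1,\ldots,\Gamma_{L+1}$ are independent and identically distributed. Therefore $q'=\Gamma_{L+1}\circ\cdots\circ\Gamma_2(q_0)$ has the same law as $q_L$, and
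\[m^{-1}\{\alpha-\expn\bar F(q_L)\}=\expn(q_{L+1}-q_L)=\expn(q_{L+1}-q').\]
Both $q_{L+1}$ and $q'$ are images under $\Gamma_{L+1}\circ\cdots\circ\Gamma_2$, of $q_1$ and $q_0$ respectively. On ${\cal G}$ this gives $|q_{L+1}-q'|\le(1-f/m)^L$, which is negligible. In all cases $|q_{L+1}-q'|\le CLW$ and $|\bar F|\le CW$. Hence $\expn\bar F(q_L)-\alpha$ is negligible, and (\ref{eq:bias}) completes the proof.\done

We now prove Theorem~\ref{thm:gen}.

{\em Part (i).} Put $D(\vartheta)=N^\tau(\vartheta-\hat\theta_N)-\hat q(\vartheta)$. The pilot quantiles satisfy
\begin{equation}\label{eq:affine}
q_\pm(\vartheta)=q_\pm(\theta)+\ell^\tau(\vartheta-\theta),
\end{equation}
and so does $q_0$. Thus $D$ is continuous and tends to $\pm\infty$ at $\pm\infty$. It follows that ${\cal I}(\alpha)$ is finite and $D({\cal I}(\alpha))=0$.

At each point, the pilot empirical distribution function at $\theta$ has variance at most $K^{-1}+\beta(\ell)$. Hence $q_\pm(\theta)\to x_\alpha$ in probability. With $Z=N^\tau\{{\cal I}(\alpha)-\hat\theta_N\}$, equation (\ref{eq:affine}) gives
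\[Z=x_\alpha+o_p(1)+(\ell/N)^\tau(Z-T_N).\]
So $Z\to x_\alpha$ in probability, and the coverage probability $\prob(T_N\le Z)$ tends to $\alpha$.

{\em Parts (ii) and (iii).} The claims are trivial if $(1-\epsilon)r\le\epsilon$. Otherwise (\ref{eq:sizes}) holds. The joint law of $J+1$ stretches separated by gaps of length $\ell$ is within $J\beta(\ell)$ of the product of their laws in total variation (Yu, 1994, Corollary~2.7). Both $J\beta(\ell)$ and $W\ell^{-r}$ are $O(n^{\epsilon-(1-\epsilon)r})$. We may therefore assume that the stretches are independent. Lemma~\ref{lem:core}, applied at the true $\theta$, proves (iii).

For (ii), on the event that the pilot empirical distribution function is within $K^{-1/2}\log n$ of $G_\ell$, we have $|\tilde\theta-\theta|\le C\ell^{-\tau}$. So using $\tilde\theta$ in Step 2 translates each batch by at most $C(2^{2m}\ell_0/\ell)^\tau\le n^{-c}$. Lemma~\ref{lem:core} now gives the required bound for $\prob\{D(\theta)\le0\}$.

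It remains to show that, on ${\cal G}$, we have $\theta\le{\cal I}(\alpha)$ if and only if $D(\theta)\le0$. It is enough to prove that $D(\vartheta)\ge D(\theta)$ for all $\vartheta\ge\theta$. If $\vartheta-\theta\ge N^{-\tau}$, then (\ref{eq:affine}) gives
\[D(\vartheta)-D(\theta)\ge(N^\tau-\ell^\tau)(\vartheta-\theta)-\{q_+(\theta)-q_-(\theta)\}>0.\]
Now let $0\le\vartheta-\theta\le N^{-\tau}$. The weights do not depend on $\vartheta$. The starting value $q_0$ and each $\hat G_{l,i}$ are translated by at most $(2^M\ell/N)^\tau=n^{-\epsilon\tau+o(1)}$. So (\ref{eq:c1}) holds on the middle half of $I$, with a smaller $c_2$. As before, the iterates stay in a shrinking neighbourhood of $x_\alpha$ on which $0\le\Gamma_l'\le1$, and $\hat q(\vartheta)=q_L(\vartheta)$. On that neighbourhood $|\partial\hat F_l/\partial\vartheta|\le CW(2^M\ell)^\tau$. Differentiating (\ref{eq:rm}) gives
\[|\partial q_L/\partial\vartheta|\le\ell^\tau+CLW(2^M\ell)^\tau<N^\tau.\]
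Hence $D$ is increasing on this range, as required.

All the bounds depend on the process and the estimator only through the constants and functions in (A1) and (A2). This gives the uniformity.\done

\subsection{Proof of Theorem~\ref{thm:lrd}}
Write $\iota^2=-1$, $\hat f(\omega)=\int f(x)e^{\iota\omega x}dx$ and $\varphi_i=\varphi(\cdot-i+1)$. Powers of $\iota\omega$ use the principal branch. Put
\[V_b=b^{1/2-d}(\tilde Y_1,\ldots,\tilde Y_k)\tp,\qquad V_b^\circ=b^{1/2-d}(Y_1-\theta,\ldots,Y_k-\theta)\tp.\]
Then $C_b$ and $T_b$ are the same function of $V_b$ and $V_b^\circ$ respectively. Both vectors have the form $\sum_jv_je_j$ with $v_j\in{\mathbb R}^k$.

Call such a vector {\em regular} if $\max_j\|v_j\|\le Cb^{-1/2}$ and the eigenvalues of $\sum_jv_jv_j\tp$ lie in $[1/C,C]$. Regular vectors have bounded cumulants, and hence bounded moments, of every order. Call a function of $b$ {\em expandable} if, for every $A$, it equals a constant, plus finitely many multiples of terms $b^{-\rho}(\log b)^a$ with $\rho>0$, plus $O(b^{-A})$.

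\begin{lem}\label{lem:cum}
For large $b$, the vectors $V_b$ and $V_b^\circ$ are regular, and their covariance matrices converge to a common nonsingular $\Sigma$. Every cumulant of $V_b$ is expandable, and those of order at least three tend to zero. Also
\[\expn\|V_b-V_b^\circ\|^2=O\big(b^{-(\kappa-1)(1-2d)}\big).\]
\end{lem}
{\em Proof.} Put $R=B/b$; the value $R=\infty$ will denote $V_b^\circ$. Let $H_i(\lambda)$ be the Fourier series of the weights defining $Y_i$. Let ${\cal M}(z)$ be the generating polynomial of the moving average, and put $a(z)=\sum_ja_jz^j$. The $i$th coordinates of the $v_j$ satisfy
\begin{equation}\label{eq:ft}
\sum_jv_j^{(i)}e^{\iota j\lambda}=b^{1/2-d}H_i(\lambda)\{1-{\cal M}(e^{-\iota\lambda})\}^\nu a(e^{-\iota\lambda}),
\end{equation}
with the factor in braces omitted if $R=\infty$. On $[-\pi,\pi]$ we have $|H_i|\le1$, $|a(e^{-\iota\lambda})|\le C|\lambda|^{-d}$ and $|{\cal M}(e^{-\iota\lambda})|\le C(1+B|\lambda|)^{-1}$. Parseval's identity gives $\expn\|V_b-V_b^\circ\|^2\le Cb^{1-2d}B^{2d-1}$, which is the last claim.

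{\em Reduction to integrals.} Fix a large integer $A$. By Poisson summation, uniformly on $[-\pi,\pi]$,
\[H_i(\lambda)=\hat\varphi_i(b\lambda)+O(b^{-A-1}),\qquad{\cal M}(e^{-\iota\lambda})=\hat\varphi(-B\lambda)+O(b^{-A-1}).\]
By Taylor's theorem,
\[a(e^{-\iota\lambda})=\sum_{s<A}\gamma_s(\iota\lambda)^{s-d}+O(|\lambda|^{A-d}),\]
with real $\gamma_s$ and $\gamma_0=\eta(1)$. Define real functions $\Phi_{i,s,R}$ by
\[\hat\Phi_{i,s,R}(\omega)=\hat\varphi_i(\omega)(\iota\omega)^{s-d}\{1-\hat\varphi(-R\omega)\}^\nu,\]
again omitting the last factor if $R=\infty$. These functions and all their derivatives are bounded in $L^2\cap L^\infty$, uniformly in $R$. The sequence $\Phi_{i,s,R}(j/b)$ has Fourier series $b\sum_{u\in{\mathbb Z}}\hat\Phi_{i,s,R}(b\lambda+2\pi ub)$, in which the terms $u\ne0$ are smaller than every power of $b$. So (\ref{eq:ft}) and Parseval's identity give
\begin{equation}\label{eq:v}
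v_j^{(i)}=b^{-1/2}\sum_{s<A}\gamma_sb^{-s}\Phi_{i,s,R}(j/b)+\varepsilon_j^{(i)},\qquad\sum_j|\varepsilon_j^{(i)}|^2=O(b^{-2A}).
\end{equation}
In particular, $\max_j\|v_j\|=O(b^{-1/2})$.

A cumulant of order $p\ge2$ equals the $p$th cumulant of $e_0$ times $\sum_jv_j^{(i_1)}\cdots v_j^{(i_p)}$. Insert (\ref{eq:v}). A product of at least two of the functions $\Phi$ has all its derivatives bounded in $L^1$. So Poisson summation replaces its Riemann sum by its integral, with an error smaller than every power of $b$. Up to $O(b^{-A})$, the cumulant is thus a fixed linear combination of terms
\begin{equation}\label{eq:int}
b^{1-p/2-s_1-\cdots-s_p}\int\prod_{u=1}^p\Phi_{i_u,s_u,R}(x)\,dx.
\end{equation}
As $R\to\infty$, $\Phi_{i,s,R}\to\Phi_{i,s,\infty}$ in $L^2\cap L^\infty$. Hence the higher cumulants tend to zero, and both covariance matrices tend to
\[\Sigma_{ii'}=\frac{\eta(1)^2\,\expn e_0^2}{2\pi}\int\hat\varphi_i(\omega)\overline{\hat\varphi_{i'}(\omega)}\,|\omega|^{-2d}d\omega.\]
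This matrix is nonsingular because the $\varphi_i$ are linearly independent.

{\em Expansion in $R$.} Since $R=b^{\kappa-1}$, it remains to show that the integral in (\ref{eq:int}) is expandable as a function of $R$. It has a finite limit, so it is enough to expand it in real powers of $R$ and logarithms; no growing term can then survive.

Define $\zeta\in C_c^\infty$ by $\hat\zeta(\omega)=1-\{1-\hat\varphi(-\omega)\}^\nu$, and $Z_s$ by $\hat Z_s=(\iota\omega)^{s-d}\hat\zeta$. Taylor expansion of $\hat\varphi_i$ at zero gives constants $\mu_{i,u}$ such that
\[\Phi_{i,s,R}(x)=\Phi_{i,s,\infty}(x)-\sum_{u<A}\mu_{i,u}R^{d-s-u-1}Z_{s+u}(x/R)+O(R^{-A})\]
in $L^2\cap L^\infty$. Each of the functions $\Phi_{i,s,\infty}$ and $Z_s$ is a constant multiple of a fractional integral $\int_0^\infty g^{(s+1)}(x+y)y^d\,dy$ with $g\in C_c^\infty$. It is therefore smooth and bounded, and vanishes for large positive $x$. As $x\to-\infty$ it has a complete expansion in the powers $|x|^{d-1-j}$, $j\ge0$.

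We are left with integrals $\int f_1(x)f_2(x/R)\,dx$, where $f_1$ and $f_2$ are products of such functions, with at least two factors in total. They converge because $2(1-d)>1$. If either product is empty, the integral is a constant or a constant times $R$. Otherwise split it at $x=-R^{1/2}$.

On $x>-R^{1/2}$, replace $f_2$ by its Taylor polynomial of degree $A-1$ at zero. The error is $O(R^{(1-A)/2})$, and the terms are multiples of
\[R^{-j}\int_{-R^{1/2}}^\infty x^jf_1(x)\,dx.\]
These expand in powers and logarithms, by termwise integration of the expansion of $f_1$ at $-\infty$.

On $x<-R^{1/2}$, replace $f_1$ by its expansion with remainder $O(|x|^{-A})$. The error is again $O(R^{(1-A)/2})$, and the terms are multiples of
\[R^{1-\sigma}\int_{-\infty}^{-R^{-1/2}}|y|^{-\sigma}f_2(y)\,dy,\qquad\sigma\ge1-d.\]
These expand in powers and logarithms, by Taylor expansion of $f_2$ at zero. As $A$ is arbitrary, the proof is complete.\done

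We use the following observation twice. Suppose that two functions on ${\mathbb R}^k$ differ by at most $\delta\le1$, and that $\int(1+\|v\|)^{2k}|f(v)|\,dv$ is bounded for both. Splitting at $\|v\|^k=\delta^{-1/3}$ shows that
\begin{equation}\label{eq:l1}
\mbox{their $L^1$ distance is }O(\delta^{2/3}).
\end{equation}

\begin{lem}\label{lem:tv}
Let $V$ and $V'$ be regular and let $b$ be large. Then
\begin{equation}\label{eq:cf}
|\expn e^{\iota u\tp V}|\le(1+c\|u\|^2/b)^{-cb}.
\end{equation}
For $y\in{\mathbb R}^k$, the total variation distance between the laws of $V$ and $V'+y$ is at most $C\delta^{1/2}$, where $\delta=(\expn\|V-V'\|^2)^{1/2}+\|y\|$.
\end{lem}
{\em Proof.} By (B2), $|\expn e^{\iota se_0}|$ is below one for $s\ne0$, behaves quadratically at zero, and is $O(1/|s|)$ at infinity. It is therefore at most $(1+cs^2)^{-1/2}$.

Write $(u\tp v_j)^2=x_jC^2\|u\|^2/b$. By regularity, $0\le x_j\le1$ and $\sum_jx_j\ge b/C^3$. The inequality $\log(1+x_jz)\ge x_j\log(1+z)$ for $z\ge0$ now gives (\ref{eq:cf}).

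For the second claim we may assume $\delta\le1$. The two characteristic functions differ by at most $\delta\|u\|$, and also by at most twice the bound in (\ref{eq:cf}). Taking the geometric mean of these bounds with weights $3/4$ and $1/4$, Fourier inversion shows that the densities differ by $O(\delta^{3/4})$. Now apply (\ref{eq:l1}).\done

\begin{lem}\label{lem:edge}
The laws $G_b$ of $C_b$ satisfy (A1) for arbitrarily large values of the order.
\end{lem}
{\em Proof.} By (\ref{eq:cf}), the integral of $|\expn e^{\iota u\tp V_b}|$ over $\|u\|>\log b$ is smaller than every power of $b$. For $\|u\|\le\log b$, expand the logarithm of each factor $\expn e^{\iota u\tp v_je_j}$ to order $p$. By regularity, the total remainder is $O\{\|u\|^{p+1}b^{(1-p)/2}\}$. Take $p$ large, insert the cumulant expansions of Lemma~\ref{lem:cum}, and expand the exponential about $-u\tp\Sigma u/2$. Fourier inversion shows that, for any $A$, the density of $V_b$ is
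\[\phi_\Sigma(v)\Big\{1+\sum b^{-\rho}(\log b)^aP_{\rho,a}(v)\Big\}+O(b^{-A})\]
uniformly in $v$. Here $\phi_\Sigma$ is the $N(0,\Sigma)$ density, and the sum is finite, with exponents $\rho>0$ and polynomials $P_{\rho,a}$. By (\ref{eq:l1}), the expansion also holds in $L^1$, with remainder $O(b^{-2A/3})$.

Use as coordinates the average $\bar v$ and the vector $v^\perp$ of deviations from it. The event $C_b\le x$ is $\{-\bar v\le x\|v^\perp\|\}$. Integrating first over $\bar v$ shows that the integral of a polynomial times $\phi_\Sigma$ over this set is a bounded, Lipschitz and infinitely differentiable function of $x$. For the leading term the derivative is positive. This gives (A1) for any order below $2A/3$ that is not one of the exponents.\done

We now prove Theorem~\ref{thm:lrd}. The first task is to show that the statistics are nearly independent. The filtered series is $\tilde X_t=\sum_j\tilde a_je_{t-j}$, where
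\[\sum_j\tilde a_jz^j=\Big\{\frac{1-{\cal M}(z)}{1-z}\Big\}^\nu(1-z)^{\nu-d}\eta(z).\]
The ratio in braces is a polynomial of degree below $B$, with coefficients in $[0,1]$. The coefficients of $(1-z)^{\nu-d}\eta(z)$ are $O(j^{d-\nu-1})$. Hence
\[|\tilde a_j|\le CB^\nu j^{d-\nu-1}\qquad(j\ge2\nu B).\]

Consider one of the $J$ stretches. Its length parameter satisfies $b\ge\ell_0\to\infty$ and $B\le n^{1/4+o(1)}$. Write its vector as $V=V'+V''$, where $V''$ collects the innovations that precede its gap. Since the gap has length at least $n^{1/2}$,
\[(\expn\|V''\|^2)^{1/2}\le Cb\,(B/n^{1/2})^\nu\le n^{1-\nu/5}.\]
In particular, $V'$ is regular.

The main root $T_N$ and the statistics from all earlier stretches are functions of the innovations that precede the gap, and $V'$ is independent of those innovations. Given them, $V$ has the law of $V'+y$ with $y=V''$. By Lemma~\ref{lem:tv}, the expected total variation distance between this conditional law and the law of $V$ is $O(n^{1/2-\nu/10})$. Add these errors over the $J\le n^{1/2}$ stretches, in time order. The joint law of $T_N$ and the $J$ statistics is then within $O(n^{1-\nu/10})=O(n^{-r})$ of the product of their laws. So we may assume independence.

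The statistic $C_N$ cannot be computed from the sample, but its law $G_N$ is well defined. By Lemmas~\ref{lem:cum} and \ref{lem:tv},
\[\sup_x|\prob(T_N\le x)-G_N(x)|=O\big(N^{-(\kappa-1)(1-2d)/4}\big)=O(n^{-r}).\]
By Lemma~\ref{lem:edge}, (A1) holds with some order $r'>4\kappa(r+1)$, and (\ref{eq:sizes}) holds with $r'$ in place of $r$. Lemma~\ref{lem:core} gives
\[\prob\{\theta\le{\cal J}(\alpha)\}=\expn\,G_N(\hat q)+O(n^{-r})=\alpha+O(W\ell^{-r'}+n^{-r})=\alpha+O(n^{-r}).\]
It also gives the statement about $\hat q$, because $C_b$ and $T_b$ have the same limit law.\done

\subsection{Proof of Theorem~\ref{thm:low}}
Put $Y_i=\theta-X_i$, which is uniform on $[0,1]$ under $P_0$, and put $y=x_\alpha/4$. Let $P_1$ give $Y_i$ the density $1+\delta_ng$, where
\[g=1_{[y/n,\,2y/n]}-1_{[5y/n,\,6y/n]},\qquad\delta_n=cn^{-r}.\]
The two distribution functions of $Y_1$ differ only on $[y/n,6y/n]$, and there by at most $\delta_ny/n$. So the two versions of $G_b$ differ by at most
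\[b(1-y/n)^{b-1}\delta_ny/n\le C\delta_n(n/b)^r.\]
Thus $P_1\in{\cal P}_r$ if $c$ is small.

Let $Z=\sum_{i=1}^ng(Y_i)$. Under $P_0$ it has mean zero and variance $2y$. The likelihood ratio is $\prod_i\{1+\delta_ng(Y_i)\}=1+\delta_nZ+R_n$, and orthogonality of the products gives $\expn_0R_n^2=O(\delta_n^4)$. For the event $E=\{\theta\le U_n\}$, therefore,
\[P_1(E)-P_0(E)=\delta_n\expn_0(Z1_E)+O(\delta_n^2).\]
By hypothesis, $E$ differs from $E_0=\{n\min_iY_i\le x_\alpha\}$ by an event whose $P_0$-probability tends to zero. Also
\[\expn_0(Z1_{E_0})=-\expn_0(Z1_{E_0^c})=y(1-x_\alpha/n)^{n-1}\to y(1-\alpha).\]
By the Cauchy--Schwarz inequality, $\expn_0(Z1_E)$ has the same limit. Hence $P_1(E)-P_0(E)\sim cy(1-\alpha)n^{-r}$, and one of the two coverage errors is at least half this difference.\done

\section*{References}
{\small\setlength{\parindent}{0pt}
Andrews, D.W.K., Lieberman, O. and Marmer, V. (2006). {\em J. Econometrics} 133, 673--702.

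Angelopoulos, A.N., Cand\`es, E.J. and Tibshirani, R.J. (2023). arXiv:2307.16895.

Bai, S. and Taqqu, M.S. (2017). {\em Ann. Statist.} 45, 2365--2399.

Bertail, P. (1997). {\em Bernoulli} 3, 149--179.

Bertail, P. and Politis, D.N. (2001). {\em Canad. J. Statist.} 29, 667--680.

Bhattacharya, R.N. and Ghosh, J.K. (1978). {\em Ann. Statist.} 6, 434--451.

Bickel, P.J. and Freedman, D.A. (1981). {\em Ann. Statist.} 9, 1196--1217.

Bickel, P.J., G\"otze, F. and van Zwet, W.R. (1986). {\em Ann. Statist.} 14, 1463--1484.

Bickel, P.J., G\"otze, F. and van Zwet, W.R. (1997). {\em Statist. Sinica} 7, 1--31.

Bickel, P.J. and Yahav, J.A. (1988). {\em J. Amer. Statist. Assoc.} 83, 387--393.

Dieuleveut, A., Durmus, A. and Bach, F. (2020). {\em Ann. Statist.} 48, 1348--1382.

Flandrin, P. (1992). {\em IEEE Trans. Inform. Theory} 38, 910--917.

Gibbs, I. and Cand\`es, E.J. (2021). {\em Adv. Neural Inf. Process. Syst.} 34.

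G\"otze, F. and Hipp, C. (1983). {\em Z. Wahrsch. Verw. Gebiete} 64, 211--239.

G\"otze, F. and K\"unsch, H.R. (1996). {\em Ann. Statist.} 24, 1914--1933.

Hall, P., Jing, B.-Y. and Lahiri, S.N. (1998). {\em Statist. Sinica} 8, 1189--1204.

Hall, P. and Martin, M.A. (1988). {\em Biometrika} 75, 661--671.

Han, Q. and Kato, K. (2022). {\em Ann. Appl. Probab.} 32, 1459--1498.

He, S., Lam, H. and Yan, Y. (2026). arXiv:2606.25968.

Lahiri, S.N. (1993). {\em Statist. Probab. Lett.} 18, 405--413.

Lee, S.M.S. and Lai, P.Y. (2008). arXiv:0804.4361.

Massart, P. (1990). {\em Ann. Probab.} 18, 1269--1283.

Nordman, D.J. and Lahiri, S.N. (2005). {\em Econometric Theory} 21, 1087--1111.

Politis, D.N. and Romano, J.P. (1994). {\em Ann. Statist.} 22, 2031--2050.

Politis, D.N. and Romano, J.P. (1999). {\em J. Multivariate Anal.} 68, 1--25.

Poskitt, D.S., Grose, S.D. and Martin, G.M. (2015). {\em J. Econometrics} 188, 94--110.

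Robbins, H. and Monro, S. (1951). {\em Ann. Math. Statist.} 22, 400--407.

Yu, B. (1994). {\em Ann. Probab.} 22, 94--116.
\par}

\end{document}
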